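\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\ld}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\De}{\Delta}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\hQ}{\widehat{Q}}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\dv}{div}

\title{Li--Yau estimate and Liouville theorem for a semilinear parabolic equation in the full subcritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{semilinear parabolic equation, Li--Yau estimate, Liouville theorem, ancient solution, Sobolev exponent}

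\begin{document}

\begin{abstract}
We prove a local Li--Yau estimate for positive solutions of
\[ \p_tf-\De f=a(x,t)f^p,\qquad a>0, \]
under a lower Ricci curvature bound, for every $p>1$ below the Sobolev exponent. This range is optimal. The coefficients of the gradient and reaction terms may be arbitrarily close to $1$, and only first derivatives of $a$ are used. When the Ricci curvature is nonnegative and $a$ is constant, it follows that every positive ancient solution is constant in space and that no positive eternal solution exists. The proof rests on an Obata type integral inequality for $1+f$ and on an energy inequality for the negative part of the time derivative.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $(M,g)$ is a complete connected Riemannian manifold of dimension $n\ge1$ with
\begin{equation}\label{e:ric}
\Ric\ge-(n-1)\ka g
\end{equation}
for some $\ka\ge0$. We are concerned with positive classical solutions of
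\begin{equation}\label{e:main}
\p_tf-\De f=a(x,t)f^p,
\end{equation}
where $p>1$ and $a$ is a positive $C^1$ function. We determine exactly for which $p$ these solutions obey a local estimate of Li--Yau type.

We begin with the background for the model equation
\begin{equation}\label{e:fujita}
\p_tf-\De f=f^p.
\end{equation}
Write $p_S=\frac{n+2}{n-2}$ if $n\ge3$ and $p_S=+\infty$ if $n\le2$. Gidas and Spruck \cite{GS} proved that \eqref{e:fujita} has no positive stationary solution when $\Ric\ge0$ and $p<p_S$. Lu \cite{Lu} obtained local gradient estimates for stationary solutions in the same range.

On $\R^n$, positive eternal solutions of \eqref{e:fujita} were excluded by Bidaut-V\'eron \cite{BV} for $p<\frac{n(n+2)}{(n-1)^2}$ and by Quittner \cite{Q16,Q21} for all $p<p_S$. Together with the work of Pol\'a\v cik--Quittner--Souplet \cite{PQS} and Merle--Zaag \cite{MZ}, this shows that positive ancient solutions on $\R^n$ depend only on time. Recently Guo, Wang and Yuan \cite{GWY} found another proof of Quittner's theorem, which also covers H\'enon weights. These proofs of the full range use the Giga--Kohn monotonicity formula \cite{GK} or Pohozaev identities. Neither tool is available under \eqref{e:ric} alone.

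On manifolds, Castorina, Catino and Mantegazza \cite{CCM22} treated eternal solutions for $\Ric\ge0$, $n\ge5$ and $p<p_S$, assuming that they are bounded and monotone in time. For general solutions, the method of Li and Yau \cite{LY} was developed in \cite{L91,CCM23,LZ,CDM}. Chen, Du and Ma \cite{CDM} reached the range $1<p<p_D$, where
\[
p_D=\frac{n+2+\sqrt{n^2+8n}}{2(n-1)}\qquad(n\ge3).
\]
Song and Wu \cite[Theorem 1.1]{SW} extended this to \eqref{e:main}. For $n\ge3$ and $p<p_D$, and under the assumption $|\p_ta|/a+|\De a|/a+|\n a|^2/a^2\le K$, they found $\ld\in(0,1)$ and $\delta>0$ such that
\begin{equation}\label{e:SW}
\ld\frac{|\n f|^2}{f^2}-\frac{f_t}{f}+\delta af^{p-1}\le C\Big(\frac1T+\frac1{R^2}+\ka+K\Big)\quad\text{on }P_{R/2,T/2}
\end{equation}
for every positive solution on $P_{R,T}=B(o,R)\times(t_0-T,t_0]$. For $n\le3$ they also obtained such an estimate when $1<p<8/n$. They record the Liouville theorem for $\Ric\ge0$ and all $1<p<p_S$ as an open problem.

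\medskip

Our main result closes the gap between these ranges and $p_S$.

\begin{thm}\label{thm:main}
Let $(M,g)$ satisfy \eqref{e:ric} and let $1<p<p_S$. Assume that $a\in C^1(P_{R,T})$ is positive and that, for some $K\ge0$,
\begin{equation}\label{e:A}
\frac{|\p_ta|}{a}+\frac{|\n a|^2}{a^2}\le K .
\end{equation}
Then for every $\ld\in(0,1)$ and every positive solution $f$ of \eqref{e:main} on $P_{R,T}$,
\begin{equation}\label{e:LY}
\ld\frac{|\n f|^2}{f^2}-\frac{f_t}{f}+\ld af^{p-1}\le C(n,p,\ld)\Big(\frac1T+\frac1{R^2}+\ka+K\Big)
\quad\text{on }P_{R/2,T/2}.
\end{equation}
\end{thm}

\begin{rmk}
Theorem \ref{thm:main} improves \eqref{e:SW} in three ways. The exponent $p_D$ is replaced by $p_S$; for $n=3$ these are about $2.69$ and $5$, and for $n\le2$ every $p>1$ is allowed. Any pair $\ld,\delta\in(0,1)$ is admissible. Finally, nothing is assumed about $\De a$. The cases $p\le1$, $a<0$ and sign-changing $a$, which are also treated in \cite{SW}, are not considered here.
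\end{rmk}

\begin{rmk}
If $n\ge3$ and $p\ge p_S$, then \eqref{e:fujita} has positive stationary solutions on $\R^n$; see \cite[Section 9]{QS}. Letting $R,T\to\infty$ shows that \eqref{e:SW} then fails for all $\ld,\delta>0$. For any $p>1$, the spatially constant solutions show that it fails when $\delta>1$.
\end{rmk}

The first application is a universal blow-up rate whose leading constant is arbitrarily close to that of the ordinary differential equation.

\begin{cor}\label{cor:rate}
Under the assumptions of Theorem \ref{thm:main}, for every $\ep>0$,
\[
af^{p-1}\le\frac{1+\ep}{(p-1)(t_0-t)}+C(n,p,\ep)\Big(\frac1T+\frac1{R^2}+\ka+K\Big)
\quad\text{on }P_{R/2,T/2}\cap\{t<t_0\}.
\]
\end{cor}

The second settles the open problem above. It carries the theorems of Quittner and Merle--Zaag over to nonnegative Ricci curvature, with no growth condition on the solution and no further condition on the manifold.

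\begin{cor}\label{cor:liouville}
Let $\Ric\ge0$, $1<p<p_S$ and $T_0\le+\infty$. If $f$ is a positive solution of \eqref{e:fujita} on $M\times(-\infty,T_0)$, then
\[
f(x,t)=\big((p-1)(T_*-t)\big)^{-\frac1{p-1}}
\]
for some finite $T_*\ge T_0$. In particular, \eqref{e:fujita} has no positive solution on $M\times\R$.
\end{cor}

\medskip

Earlier proofs of \eqref{e:SW} choose $\ld$ and $\delta$ so that a quadratic form arising from Bochner's formula has a sign, and this restricts $p$. We use Bochner's formula to reduce \eqref{e:LY} to the points where $af^{p-1}$ is at least half of $\frac1{(p-1)(t_0-t)}$. These points are handled in three steps.

The first step is an upper bound for $f$. As in \cite{BV}, we combine the identity of Obata \cite{O} and Gidas--Spruck \cite{GS} with the energy estimate. For $p$ near $p_S$ the former carries a negative power of the solution as a weight, while the latter carries no weight. We apply the identity to $1+f$, so that the weight is at most $1$ and can be discarded. Shifts $f+\theta$ have been used before as a regularization with $\theta\to0$, for example in \cite{XL}; here the shift is kept at the natural scale.

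The second step is an inequality which bounds the negative part of the time derivative in $L^2$ by the initial Dirichlet energy alone. For $p<p_S$ it implies that solutions on large cylinders are almost nondecreasing in time, which is an asymptotic form of \eqref{e:LY} with $\ld=0$. The third step is a continuity argument that raises $\ld$ from $0$ to $1$. Some steps argue by contradiction, so we do not obtain an explicit constant in \eqref{e:LY}.

Section \ref{s:pointwise} contains the pointwise computation and the reduction. The first two steps are carried out in Sections \ref{s:integral} and \ref{s:energy}. The third step and the corollaries are in Section \ref{s:proof}.

\section{Pointwise differential inequality}\label{s:pointwise}

Fix $n$ and $1<p<p_S$, and put
\[
s=p-1,\qquad m=\frac{2(p+1)}{p-1}=2+\frac4s .
\]
The condition $p<p_S$ is equivalent to $m>n$. Positive constants $c,C$ may always depend on $n$ and $p$. We write $d=d(o,\cdot)$, $B_r=B(o,r)$ and
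\[
Q_r(x,t)=B(x,r)\times(t-r^2,t],\qquad \hQ_r(x,t)=B(x,r)\times(t-r^2,t+r^2).
\]
The center is omitted when it is $(o,0)$.

Since $a$ is $C^1$, interior regularity shows that $f$ is locally $C^{2+\beta,1+\beta/2}$ for all $\beta<1$, and that $f_t$ and $\n f$ are locally $W^{2,1}_q$ for all $q<\infty$. Differential inequalities are understood in the sense of distributions, and the maximum principle is used in its weak form. We need two standard facts.

\begin{itemize}
\item[(F1)] (Laplacian and volume comparison.) We have $\De d^2\le4n$ on $B_r$ if $\ka r^2\le1$, and $|B_r|\le C(n)(r/\rho)^n|B_\rho|$ if $0<\rho\le r$ and $\ka r^2\le4$.
\item[(F2)] (Mean value, H\"older and Harnack inequalities; Saloff-Coste \cite{SC}.) Let $\ka\le1$, and let $w$ be a weak solution of $w_t-\De w=Vw+F$ on $Q_1$, with $|V|\le\Lambda$ and $F$ bounded. There are $C$ and $\beta\in(0,1)$, depending only on $n$ and $\Lambda$, such that
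\[
\|w\|_{C^{\beta,\beta/2}(Q_{1/2})}\le C\Big(\frac1{|B_1|}\iint_{Q_1}w^2\Big)^{1/2}+C\sup|F| .
\]
If $w\ge0$, then also $w(o,-\frac12)\le C\inf_{B_{1/2}}w(\cdot,0)+C\sup|F|$.
\end{itemize}
The term $F$ in (F2) is handled as usual, by subtracting on each cylinder the solution with zero parabolic boundary values. We also use (F2) on other cylinders, by rescaling.

For a positive solution $f$ of \eqref{e:main}, set
\[
h=\ln f,\qquad Y=|\n h|^2,\qquad Z=af^s,\qquad G_\ld=\ld(Y+Z)-h_t .
\]
Thus $G_\ld$ is the left side of \eqref{e:LY}, and
\begin{equation}\label{e:h}
h_t-\De h=Y+Z .
\end{equation}
The \emph{rescaling at $(x_1,t_1)$ by $r$} has base point $x_1$ and is given by
\begin{equation}\label{e:scale}
\tilde g=r^{-2}g,\qquad
\tilde f(x,t)=\big(r^2a(x_1,t_1)\big)^{1/s}f(x,t_1+r^2t),\qquad
\tilde a(x,t)=\frac{a(x,t_1+r^2t)}{a(x_1,t_1)} .
\end{equation}
It preserves \eqref{e:main} and multiplies $Y$, $Z$, $G_\ld$, $\ka$ and $K$ by $r^2$. The same is true if the factor $a(x_1,t_1)$ is omitted from both formulas, and then the values of $a$ are unchanged.

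An \emph{$R$-solution} is a positive solution of \eqref{e:main} on $Q_R$, in some pointed complete $n$-manifold, such that $a(o,0)=1$ and \eqref{e:ric}, \eqref{e:A} hold with $\ka=K=R^{-2}$. For an $R$-solution,
\begin{equation}\label{e:loga}
|\ln a|\le d/R+|t|/R^2 .
\end{equation}

The following computation is the one in \cite[Section 2]{SW}, except that the coefficient of $f^s$ is frozen. This is why $\De a$ does not appear. Let $\cL=\p_t-\De-2\langle\n h,\n\,\cdot\,\rangle$.

\begin{lem}\label{lem:bochner}
Let $0<\ld\le\theta<1$, and let $\alpha$ be a constant with $\ld a\le\alpha\le\theta a$ on some cylinder. There the function $G=\ld Y-h_t+\alpha f^s$ satisfies $G_\ld\le G\le G_\theta$ and
\begin{gather}
-\De h\ge G+(1-\theta)(Y+Z),\label{e:lap}\\
\cL G\le-\frac{2\ld}{n}(\De h)^2+sZG+2(n-1)\ka Y+Z\big(2\sqrt{KY}+K\big).\label{e:LG}
\end{gather}
\end{lem}

\begin{proof}
The bounds for $G$ are immediate, and \eqref{e:lap} follows from \eqref{e:h}. By \eqref{e:h} and Bochner's formula,
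\begin{gather*}
\cL Y=-2|\n^2h|^2-2\Ric(\n h,\n h)+2sZY+2f^s\langle\n h,\n a\rangle,\\
\cL h_t=sZh_t+a_tf^s,\qquad \cL f^s=sf^s(Z-pY).
\end{gather*}
Hence
\[
\cL G=-2\ld|\n^2h|^2-2\ld\Ric(\n h,\n h)+sZG+s(\ld a-p\alpha)f^sY+f^s\big(2\ld\langle\n h,\n a\rangle-a_t\big).
\]
Now use $\ld a\le p\alpha$, $(\De h)^2\le n|\n^2h|^2$, \eqref{e:ric} and \eqref{e:A}.
\end{proof}

The only troublesome term in \eqref{e:LG} is $sZG$. The next lemma shows that it is harmless as long as $Z$ stays below half of the rate of the ordinary differential equation.

\begin{lem}\label{lem:reduction}
Let $0<\ld<\theta<1$ and $\Lambda\ge0$. Suppose that a $1$-solution satisfies
\begin{equation}\label{e:low}
Z\le\frac1{2s|t|}+\Lambda\quad\text{on }Q_{1/2}\cap\{t<0\}\cap\{G_\theta>0\}.
\end{equation}
Then $G_\ld(o,0)\le C(n,p,\ld,\theta,\Lambda)$.
\end{lem}

\begin{proof}
Constants in this proof may depend on $\ld,\theta,\Lambda$. Put $\alpha=\sqrt{\ld\theta}$ and $r_0=\min\{\frac12,\frac14\ln\frac\theta\ld\}$. By \eqref{e:loga}, Lemma \ref{lem:bochner} applies on $Q_{r_0}$. The last two terms of \eqref{e:LG} are at most $C(1+Y+Z)^{3/2}$. So \eqref{e:lap} gives $c_0,C_0>0$ with
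\begin{equation}\label{e:LG2}
\cL G\le-c_0(G+Y)^2-c_0Z^2+sZG+C_0\quad\text{on }Q_{r_0}\cap\{G>0\}.
\end{equation}

\noindent\textbf{Claim.} Let $0<r\le r_0$, and let $V\ge0$ be continuous on $[-r^2,0)$. If $sZG\le c_0Z^2+V(t)G$ on $Q_r\cap\{t<0\}\cap\{G>0\}$, then
\[
G\le C(r)\,\eta(t)\quad\text{on }Q_{r/2}\cap\{t<0\},\qquad\text{where }\eta(t)=\exp\int_{-r^2}^tV .
\]

To see this, let $\psi=(t+r^2)^{-1}+(r^2-d^2)^{-2}\ge1$. By (F1), $|\n\psi|\le C\psi^{3/2}$ and $\psi_t-\De\psi\ge-C\psi^2$. Put $\Psi=A\eta\psi$ with $A\ge1$. On $\{G>\Psi\}$ we have $1\le\psi\le G/A$. Therefore $C_0\le C_0A^{-2}G^2$ on this set, and
\[
\cL\Psi\ge V\Psi-C\Psi\big(\psi+\sqrt{Y\psi}\big)\ge V\Psi-CA^{-1/2}(G+Y)^2 .
\]
If $A$ is a large constant, \eqref{e:LG2} yields $\cL(G-\Psi)\le V(G-\Psi)$ on $\{G>\Psi\}$. The function $G$ is bounded on $Q_r$, while $\Psi$ tends to $+\infty$ at the parabolic boundary. The maximum principle, applied up to any negative time, gives $G\le\Psi$. This proves the claim.

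Since $G\le G_\theta$, \eqref{e:low} allows us to take $r=r_0$ and $V=\frac1{2|t|}+s\Lambda$. We obtain $G\le C|t|^{-1/2}$ on $Q_{r_0/2}$. At points of this cylinder where $G>0$, it follows that
\[
sZG\le c_0Z^2+\frac{s^2}{4c_0}G^2\le c_0Z^2+C|t|^{-1/2}G .
\]
We apply the claim again, with $r=r_0/2$ and the integrable function $V=C|t|^{-1/2}$. It gives $G\le C$ on $Q_{r_0/4}\cap\{t<0\}$. By continuity, $G_\ld(o,0)\le G(o,0)\le C$.
\end{proof}

\section{Integral inequality}\label{s:integral}

The aim of this section is an upper bound for $Z$ away from the final time. Put
\[
\sigma=2+\frac{3s}{2}>p+1,\qquad k=\frac{8\sigma}{s}>4 .
\]
Then $(k-4)\sigma=k(p+1)$, so Young's inequality gives, for $\varphi,v\ge0$ and $\ep>0$,
\begin{equation}\label{e:young}
\varphi^{k-4}v^{p+1}=(\varphi^kv^\sigma)^{\frac{p+1}{\sigma}}\le\ep\varphi^kv^\sigma+C(\ep).
\end{equation}

We start with an inequality for arbitrary nonnegative functions. The identity \eqref{e:obata} in its proof is that of Obata and Gidas--Spruck \cite{O,GS}, written with the parameter $m$ in place of $n$ and with an error term.

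\begin{lem}\label{lem:elliptic}
There is $\ep_0=\ep_0(n,p)\in(0,\frac12)$ with the following property. Let $\ka\le1$, $0\le u\in C^2(B_1)$ and $|a-1|\le\ep_0$ on $B_1$. Let $\varphi$ be Lipschitz with compact support in $B_1$, with $0\le\varphi\le1$ and $|\n\varphi|\le4$. Then $v=1+u$ satisfies
\begin{equation}\label{e:elliptic}
\int\varphi^k\big(v^\sigma+v^{-2-\frac s2}|\n v|^4\big)\le C\int\varphi^k(\De u+au^p)^2+C|B_1| .
\end{equation}
\end{lem}

\begin{proof}
By approximation we may take $u$ smooth. Define
\[
w=v^{-s/2},\qquad S=\frac{m|\n w|^2+s}{2w},\qquad q=\De w-S=-\frac s2\,\frac wv\,(\De v+v^p),
\]
and consider the vector field
\[
X=\n^2w(\n w)-(\De w)\n w+\frac{m-1}{m}S\,\n w .
\]
Differentiating $2wS=m|\n w|^2+s$ gives $\frac wm\n S=X+q\n w$. By Bochner's formula,
\[
\dv X=|\n^2w|^2-(\De w)^2+\Ric(\n w,\n w)+\frac{m-1}{m}\big(S\De w+\langle\n S,\n w\rangle\big).
\]
These two relations and $S=\De w-q$ yield
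\begin{equation}\label{e:obata}
w^{m-1}\dv(w^{1-m}X)=|\n^2w|^2-\frac{(\De w)^2}{m}+\Ric(\n w,\n w)+(m-1)q\Big(\frac{|\n w|^2}{w}-\frac{\De w}{m}\Big).
\end{equation}
The first two terms on the right add up to at least $(1-\frac nm)|\n^2w|^2$, and $m>n$. Moreover $|\n w|^2/w\le S\le\sqrt n|\n^2w|+|q|$. Thus the right side of \eqref{e:obata} is at least
\[
c\big(|\n^2w|^2+S^2\big)-Cq^2-C|\n w|^2 .
\]
Multiply by $\varphi^kw^{1-m}$ and integrate by parts. Since $|X|\le C(|\n^2w|+S)|\n w|$ and $|\n w|^2\le wS$, Young's inequality gives
\[
\int\varphi^kw^{1-m}S^2\le C\int\varphi^kw^{1-m}q^2+C\int\varphi^{k-2}w^{2-m}S .
\]
After a second use of Young's inequality, the last integral may be replaced by $\int\varphi^{k-4}w^{3-m}$. Now $w^{1-m}=v^{2+s/2}$ and $S=\frac{ms^2}{8}v^{-2-s/2}|\n v|^2+\frac s2v^{s/2}$, so
\begin{equation}\label{e:weighted}
\int\varphi^k\big(v^\sigma+v^{-2-\frac s2}|\n v|^4\big)\le C\int\varphi^kv^{-\frac s2}(\De v+v^p)^2+C\int\varphi^{k-4}v^{2-\frac s2}.
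\end{equation}

At this point we use $v\ge1$. Since $|v^p-au^p|\le pv^s+\ep_0v^p$, we have
\[
v^{-\frac s2}(\De v+v^p)^2\le3(\De u+au^p)^2+3p^2v^{\sigma-2}+3\ep_0^2v^\sigma,
\qquad v^{2-\frac s2}\le v^{p+1}.
\]
Insert these bounds into \eqref{e:weighted}, and use \eqref{e:young} and $v^{\sigma-2}\le\ep v^\sigma+C(\ep)$. For small $\ep$ and $\ep_0$, the multiples of $\int\varphi^kv^\sigma$ on the right are absorbed, and \eqref{e:elliptic} follows.
\end{proof}

We call $\hQ_r(x,t)$ \emph{admissible} if $f$ is a positive solution there, $|a-1|\le\ep_0$ there, and \eqref{e:ric}, \eqref{e:A} hold with $\ka,K\le r^{-2}$. On $\R^n$, bounds like \eqref{e:ft} below are central to \cite{Q16,Q21,GWY}.

\begin{lem}\label{lem:parabolic}
If $\hQ_r$ is admissible, then
\begin{gather}
\iint_{\hQ_{r/2}}f_t^2\le Cr^{-m}|B_r|,\label{e:ft}\\
\int_{B_{r/2}}f^\sigma\le Cr^{-m-1}|B_r|+Cr\int_{B_r}f_t^2\qquad\text{at each time }|t|<r^2.\label{e:slice}
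\end{gather}
If in addition $Z\le\Lambda r^{-2}$ on $\hQ_r$, then for some $\beta\in(0,1)$ and $C$ depending on $n,p,\Lambda$,
\begin{equation}\label{e:reg}
\sup_{\hQ_{r/4}}\big(|f_t|+fY\big)+r^\beta[f_t]_{C^{\beta,\beta/2}(\hQ_{r/4})}\le Cr^{-2p/s}.
\end{equation}
\end{lem}

\begin{proof}
Note that $2\sigma/s=m+1$ and $4p/s=m+2$. So all three statements are invariant under the rescaling that leaves the values of $a$ unchanged, and we may take $r=1$. Since $\De f+af^p=f_t$, \eqref{e:slice} is contained in Lemma \ref{lem:elliptic}.

Let $0\le\varphi\le1$ be a cut-off function compactly supported in $\hQ_1$, equal to $1$ on $\hQ_{1/2}$, with $|\n\varphi|,|\varphi_t|\le4$. Multiplying \eqref{e:main} by $\varphi^kf_t$ gives
\[
\iint\varphi^kf_t^2=\iint\Big(\frac12(\varphi^k)_t|\n f|^2-f_t\langle\n\varphi^k,\n f\rangle-\frac{(a\varphi^k)_t}{p+1}f^{p+1}\Big).
\]
With $v=1+f$, it follows that $\iint\varphi^kf_t^2\le C\iint\varphi^{k-2}(|\n v|^2+v^{p+1})$. Also
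\[
\varphi^{k-2}|\n v|^2\le\ep\varphi^kv^{-2-\frac s2}|\n v|^4+C(\ep)\varphi^{k-4}v^{2+\frac s2},
\qquad v^{2+\frac s2}\le v^{p+1}.
\]
We use \eqref{e:young}, and then Lemma \ref{lem:elliptic} on each time slice. For every $\ep>0$ this gives
\[
\iint\varphi^kf_t^2\le\ep\iint\varphi^k\big(v^\sigma+v^{-2-\frac s2}|\n v|^4\big)+C(\ep)|B_1|
\le C\ep\iint\varphi^kf_t^2+C(\ep)|B_1| .
\]
Taking $\ep$ small proves \eqref{e:ft}.

Now let $Z\le\Lambda$, so that $f\le C$. We have
\begin{equation}\label{e:linearized}
(\p_t-\De)f_t=pZf_t+a_tf^p .
\end{equation}
The bounds for $f_t$ in \eqref{e:reg} follow from \eqref{e:ft}, (F1) and (F2), applied on $Q_{1/4}(x,t)$ for $(x,t)\in\hQ_{1/4}$. The rescaling at such a point by $\frac12$ is a $1$-solution with $Z\le\Lambda$. Lemma \ref{lem:reduction} with $\ld=\frac12$ and $\theta=\frac34$ gives $G_{1/2}(x,t)\le C$. Hence $fY\le2f_t+Cf\le C$.
\end{proof}

\begin{thm}\label{thm:universal}
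There is $C_1=C_1(n,p)$ such that every positive solution on $\hQ_r$ with $\ka,K\le r^{-2}$ satisfies $Z(o,0)\le C_1r^{-2}$.
\end{thm}

\begin{proof}
We may take $r=1$. Suppose that $Z(o,0)\to\infty$ along a sequence of manifolds and solutions, whose index $i$ we mostly suppress. We select points as in \cite{PQS}. Let $\varrho=\max\{d,|t|^{1/2}\}$, let $(x_i,t_i)$ maximize $(\frac12-\varrho)^2Z$ on $\{\varrho\le\frac12\}$, and put $2\delta_i=\frac12-\varrho(x_i,t_i)$. Then
\[
Z\le4Z(x_i,t_i)\ \text{ on }\hQ_{\delta_i}(x_i,t_i),\qquad
R_i^2:=\delta_i^2Z(x_i,t_i)\ge\tfrac1{16}Z(o,0)\to\infty .
\]
Rescale at $(x_i,t_i)$ by $Z(x_i,t_i)^{-1/2}$. We obtain solutions on $\hQ_{R_i}$ with
\[
f(o,0)=a(o,0)=1,\qquad Z\le4,\qquad \ka,K\le R_i^{-2}.
\]
For each fixed $L$, the cylinder $\hQ_L$ is admissible when $i$ is large. By \eqref{e:reg}, there is $\tau=\tau(n,p)\in(0,1)$ such that $f\ge\frac12$ on $\hQ_\tau$.

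Fix $2\le\rho\le L/2$. Integrate \eqref{e:slice}, with radius $\rho$, over $|t|<\tau^2$, and use \eqref{e:ft} with radius $L$. For large $i$ we get
\[
c|B_\tau|\le C\rho^{-m-1}|B_\rho|+C\rho L^{-m}|B_L| .
\]
By (F1), $c\le C\rho^{n-m-1}+C\rho L^{n-m}$, with constants independent of $\rho$ and $L$. Since $m>n$, letting first $L\to\infty$ and then $\rho\to\infty$ gives a contradiction.
\end{proof}

\section{One-sided energy inequality}\label{s:energy}

Applying Theorem \ref{thm:universal} on $\hQ_r(x,t)$ with $r^2=|t|$, we see that every $R$-solution satisfies
\begin{equation}\label{e:typeI}
Z\le C_1/|t|\quad\text{on }Q_{R/2}\cap\{t<0\}.
\end{equation}
A \emph{blow-up sequence} is a sequence of $R_i$-solutions with $R_i\to\infty$. The manifold and the coefficient may vary with $i$, and we again suppress the index. We take limits only of numerical quantities, never of the manifolds.

Fix $L$. By \eqref{e:loga}, $a\to1$ uniformly on $Q_L$ along a blow-up sequence. So \eqref{e:typeI} and \eqref{e:reg}, applied on $\hQ_r(x,t)$ with $r^2=|t|/2$, show that for large $i$
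\begin{equation}\label{e:bounds}
f\le C_2|t|^{-1/s},\qquad |f_t|+f(Y+Z)\le C_2|t|^{-p/s}\qquad\text{on }Q_L\cap\{t<0\}.
\end{equation}
Here $C_2=C_2(n,p)$ does not depend on $L$. In particular $|\n f|^2\le C_2^2|t|^{-m/2}$ there.

We shall show that blow-up sequences are asymptotically nondecreasing in time. The tool is the next lemma, whose right side does not involve the final time or the size of the reaction term. Its proof estimates the energy of the minimum of the solution over time. For the energy of the maximum over time along the heat flow and other convex gradient flows, see \cite{CS,BES}. We write $y_\pm=\max\{\pm y,0\}$.

\begin{lem}\label{lem:energy}
Let $\Omega\subset M$ be a relatively compact open set with smooth, possibly empty, boundary, and let $\alpha>0$ be a constant. Let $0\le w\in C^{2,1}(\overline\Omega\times[t_1,t_2])$ solve $w_t-\De w=\alpha w^p$ with $w=0$ on $\p\Omega$. Then
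\begin{equation}\label{e:energy}
\int_{t_1}^{t_2}\!\!\int_\Omega(w_t)_-^2\le\frac12\int_\Omega|\n w(\cdot,t_1)|^2 .
\end{equation}
\end{lem}

\begin{proof}
For nonnegative Lipschitz functions vanishing on $\p\Omega$, let
\[
E(v)=\int_\Omega\Big(\frac12|\n v|^2-\frac{\alpha}{p+1}v^{p+1}\Big).
\]
We use the two classical identities
\begin{gather}
E(\min\{u,v\})+E(\max\{u,v\})=E(u)+E(v),\label{e:lattice}\\
E(w(\cdot,t_2))=E(w(\cdot,t_1))-\int_{t_1}^{t_2}\!\!\int_\Omega w_t^2 .\label{e:dissipation}
\end{gather}
For an integer $N\ge1$ and $0\le j\le N$, put
\[
\tau_j=t_2-\frac jN(t_2-t_1),\qquad w_j=w(\cdot,\tau_j),\qquad v_j=\min\{w_0,\dots,w_j\}.
\]
For $j\ge1$ we have $\max\{v_{j-1},w_j\}=w_j+\phi_j$, where
\[
0\le\phi_j=(v_{j-1}-w_j)_+\le(w_{j-1}-w_j)_+ .
\]
Expand $E$ at $w_j$, integrate by parts, and drop the term $\frac12|\n\phi_j|^2$. This gives
\[
E(w_j+\phi_j)\ge E(w_j)-\int_\Omega w_t(\cdot,\tau_j)\phi_j-C_w\int_\Omega\phi_j^2 ,
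\]
where $C_w$ denotes constants that may depend on $w$ but not on $N$ or $j$. By \eqref{e:lattice},
\[
E(v_j)-E(v_{j-1})=E(w_j)-E(w_j+\phi_j)\le\int_\Omega\big(w_t(\cdot,\tau_j)\big)_+(w_{j-1}-w_j)_++\frac{C_w}{N^2}.
\]
Sum over $j$, and use the uniform continuity of $w_t$ and then \eqref{e:dissipation}. As $N\to\infty$,
\[
E(v_N)\le E(w(\cdot,t_2))+\iint(w_t)_+^2+o(1)=E(w(\cdot,t_1))-\iint(w_t)_-^2+o(1).
\]
Finally $0\le v_N\le w(\cdot,t_1)$, so $E(v_N)\ge-\frac{\alpha}{p+1}\int_\Omega w(\cdot,t_1)^{p+1}$. This proves \eqref{e:energy}.
\end{proof}

\begin{thm}\label{thm:monotone}
Every blow-up sequence satisfies $\liminf_{i\to\infty}f_t(o,-1)\ge0$.
\end{thm}

\begin{proof}
Fix $\gamma>0$ with $n(1+\gamma)<m$. Let $\rho\ge2$ and $L=\rho^{1+\gamma}$. We shall let $i\to\infty$ first and $\rho\to\infty$ afterwards. The constants $C$ depend on neither.

\smallskip
\noindent\textbf{Step 1: an auxiliary Dirichlet problem.}
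Choose a smooth open set $\Omega$ with $\overline{B_{2L}}\subset\Omega\subset B_{3L}$. Choose $\zeta\in C_c^\infty(B_{2L})$ with $0\le\zeta\le1$, $\zeta=1$ on $B_L$ and $|\n\zeta|\le2/L$. Put $\alpha_i=\inf_{Q_{4L}}a$, so that $\alpha_i\to1$. Let $w$ solve
\[
w_t-\De w=\alpha_iw^p\ \text{ in }\Omega,\qquad w=0\ \text{ on }\p\Omega,\qquad w(\cdot,-\rho^2)=\zeta f(\cdot,-\rho^2).
\]
Since $f$ is a supersolution of this problem, $w$ exists on $[-\rho^2,-1]$ and $0\le w\le f$. The initial value is $C^{2+\beta}$ and vanishes near $\p\Omega$, so $w\in C^{2,1}(\overline\Omega\times[-\rho^2,-1])$. By \eqref{e:bounds} and $L\ge\rho$, we have $|\n w(\cdot,-\rho^2)|^2\le C\rho^{-m}$. Lemma \ref{lem:energy} and (F1) give, for large $i$,
\begin{equation}\label{e:wt}
\int_{-\rho^2}^{-1}\int_\Omega(w_t)_-^2\le C\rho^{-m}|B_{2L}|\le C\rho^{n(1+\gamma)-m}|B_1| .
\end{equation}

\noindent\textbf{Step 2: $w$ is close to $f$ on $B_1$.}
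Let $\nu=pC_1$. We have $\alpha_i(f^p-w^p)\le pZ(f-w)$. Hence, by \eqref{e:typeI},
\[
(\p_t-\De)(f-w)\le\frac{\nu}{|t|}(f-w)+\ep_i\quad\text{on }B_L\times[-\rho^2,-1].
\]
Here $\ep_i$ is the supremum of $(a-\alpha_i)f^p$ on this set, and $\ep_i\to0$ for fixed $\rho$. So $z=(|t|/\rho^2)^\nu(f-w)$ satisfies $z_t-\De z\le\ep_i$ and $z\le C_2$ on this set, and it vanishes on $B_L\times\{-\rho^2\}$.

Fix an integer $j\ge2$ with $j\gamma\ge\nu+1$, and let $y=d^2+4(n+j)(t+\rho^2)$. By (F1),
\[
(\p_t-\De)y^j=jy^{j-1}\big(4(n+j)-\De d^2\big)-4j(j-1)d^2y^{j-2}\ge0 .
\]
The maximum principle gives $z\le C_2L^{-2j}y^j+\ep_i(t+\rho^2)$. On $B_1$ we have $y\le C\rho^2$, so
\begin{equation}\label{e:close}
0\le f-w\le C\rho^{2\nu-2j\gamma}+\ep_i\rho^{2\nu+2}\le C\rho^{-2}+\ep_i\rho^{2\nu+2}\quad\text{on }B_1\times[-2,-1].
\end{equation}

\noindent\textbf{Step 3: conclusion.}
Fix a small $\delta\in(0,1)$ and let $D_i=\big(f(\cdot,-1-\delta)-f(\cdot,-1)\big)_+$. Then
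\[
D_i\le(f-w)(\cdot,-1-\delta)+\int_{-2}^{-1}(w_t)_-\,dt .
\]
By \eqref{e:wt}, \eqref{e:close} and the Cauchy--Schwarz inequality,
\[
\limsup_{i\to\infty}\frac1{|B_1|}\int_{B_1}D_i\le C\rho^{-2}+C\rho^{\frac{n(1+\gamma)-m}{2}} .
\]
The left side does not depend on $\rho$, so it is zero. By \eqref{e:bounds}, $|\n D_i|\le C$ on $B_1$. Thus (F1) gives $D_i(o)\le Cr+Cr^{-n}|B_1|^{-1}\int_{B_1}D_i$ for every $r\in(0,1)$, and so $D_i(o)\to0$. Finally, the H\"older bound in \eqref{e:reg} gives
\[
f_t(o,-1)\ge-\delta^{-1}D_i(o)-C\delta^{\beta/2}.
\]
Let $i\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Proof of Main Results}\label{s:proof}

For $\theta\in[0,1]$, put
\[
W_\theta=-fG_\theta=f_t-\theta f(Y+Z).
\]
Without the gradient term, this is the auxiliary function of Friedman and McLeod \cite{FM}. Define
\[
I=\Big\{\theta\in[0,1]:\ \liminf_{i\to\infty}W_\theta(o,-1)\ge0\ \text{ for every blow-up sequence}\Big\}.
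\]
Theorem \ref{thm:monotone} says that $0\in I$. By \eqref{e:bounds}, along any blow-up sequence and for large $i$,
\begin{equation}\label{e:lip}
0\le W_\theta(o,-1)-W_{\theta'}(o,-1)\le C_2(\theta'-\theta)\qquad\text{whenever }\theta\le\theta' .
\end{equation}
Hence $I=[0,\theta_*]$ for some $\theta_*\in[0,1]$. Moreover, if $\theta\in I$ and $L>1$, every blow-up sequence satisfies
\begin{equation}\label{e:uniform}
\liminf_{i\to\infty}\ \inf_{B_1\times[-L,-1]}W_\theta\ge0 .
\end{equation}
Indeed, let $(x_i,t_i)\in B_1\times[-L,-1]$. Rescaling at $(x_i,0)$ by $|t_i|^{1/2}$ produces another blow-up sequence. It sends $(x_i,t_i)$ to $(o,-1)$ and multiplies $W_\theta$ by factors that stay between two positive constants.

The next lemma shows that the inequality defining $I$ is strict at the points which Lemma \ref{lem:reduction} does not cover.

\begin{lem}\label{lem:strict}
Let $\theta\in I$ and $\theta<1$. There is $c_*=c_*(n,p,\theta)>0$ such that every blow-up sequence with $Z(o,-1)\ge\frac1{2s}$ satisfies $\liminf_{i\to\infty}W_\theta(o,-1)\ge c_*$.
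\end{lem}

\begin{proof}
Throughout, $i$ is large and constants depend only on $n,p,\theta$. By \eqref{e:bounds} and $a\to1$, there are $c_1>0$ and $r\in(0,1)$ such that
\[
f\ge c_1,\qquad Z\ge c_1,\qquad f+Y+Z\le C\qquad\text{on the closure of }U=Q_r(o,-1).
\]

\noindent\textbf{Case 1: $\theta=0$.}
Fix $L\ge3$ with $C_2L^{-1/s}\le c_1/2$. Then $f(o,-L)\le c_1/2$, while $f(o,-1-r^2)\ge c_1$. So there is $t_i\in[-L,-1-r^2]$ with $f_t(o,t_i)\ge c_1/(2L)$.

By \eqref{e:uniform}, there are positive numbers $\ep_i\to0$ such that $\phi=f_t+\ep_i\ge0$ on $B_1\times[-L-1,-1]$. By \eqref{e:linearized}, $\phi_t-\De\phi=pZ\phi+F_i$ on this set, where $Z\le C_1$ and $F_i=a_tf^p-\ep_ipZ\to0$ uniformly. Divide $[t_i,-1]$ into $\lceil2L\rceil$ equal intervals, each of length at most $\frac12$. Applying the Harnack inequality in (F2) across each of them gives
\[
\frac{c_1}{2L}\le\phi(o,t_i)\le C\phi(o,-1)+C\sup|F_i| .
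\]
This proves the lemma when $\theta=0$.

\smallskip
\noindent\textbf{Case 2: $\theta>0$.}
Let $\theta_1=\frac{1+\theta}2$ and $\alpha_i=\theta\sup_Ua$. Then $\theta a\le\alpha_i\le\theta_1a$ on $U$, so Lemma \ref{lem:bochner} applies to $G=\theta Y-h_t+\alpha_if^s$, with $(\theta,\theta_1)$ in place of $(\ld,\theta)$. The function $W=-fG$ differs from $W_\theta$ by $o(1)$, uniformly on $U$. By \eqref{e:uniform}, there are positive numbers $\ep_i\to0$ such that $\phi=W+\ep_i\ge0$ on $U$.

Since $(\p_t-\De)(fG)=f\cL G+ZfG$, inequalities \eqref{e:LG} and \eqref{e:lap} give
\[
\phi_t-\De\phi\ge\frac{2\theta}{n}f(\De h)^2+pZW-o(1)\ge\frac{2\theta c_1}{n}(\De h)^2-o(1),
\qquad-\De h\ge(1-\theta_1)c_1-\frac{\phi}{c_1}.
\]
Hence there are $\mu_0,c_2>0$ such that $\phi_t-\De\phi\ge c_2$ on $U\cap\{\phi<\mu_0\}$. Put
\[
\psi=\mu\,(r^2+1+t-d^2),\qquad\mu=\min\Big\{\mu_0,\frac{c_2}{4n+1}\Big\}.
\]
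Then $\psi\le\mu_0$ on $U$, $\psi\le0$ on the parabolic boundary of $U$, and $\psi_t-\De\psi\le c_2$ by (F1). Thus $\psi-\phi$ is a subsolution of the heat equation wherever it is positive. The maximum principle gives $\phi\ge\psi$ on $U$. In particular $\phi(o,-1)\ge\mu r^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first prove the following statement.
\begin{itemize}
\item[($*$)] If $\theta\in I$ and $\theta<1$, there is $\theta'\in(\theta,1)$ such that Theorem \ref{thm:main} holds for every $\ld\in(0,\theta')$.
\end{itemize}
Choose $\theta'\in(\theta,1)$ with $C_2(\theta'-\theta)\le c_*/2$. There is $R_0=R_0(n,p,\theta)\ge2$ such that, for every $R$-solution with $R\ge R_0$,
\begin{equation}\label{e:high}
Z(o,-1)\ge\frac1{2s}\quad\Longrightarrow\quad G_{\theta'}(o,-1)\le0 .
\end{equation}
Otherwise some blow-up sequence would have $Z(o,-1)\ge\frac1{2s}$ and $W_{\theta'}(o,-1)<0$, contrary to Lemma \ref{lem:strict} and \eqref{e:lip}.

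Consider a $1$-solution and a point $(x,t)\in Q_{1/2}$ with $t<0$ and $G_{\theta'}(x,t)>0$. If $|t|\le(2R_0)^{-2}$, the rescaling at $(x,0)$ by $|t|^{1/2}$ restricts to an $R_0$-solution, and \eqref{e:high} gives $Z(x,t)<\frac1{2s|t|}$. If $|t|>(2R_0)^{-2}$, then \eqref{e:typeI} gives $Z(x,t)\le4C_1R_0^2$. So \eqref{e:low} holds with $\theta'$ in place of $\theta$ and $\Lambda=4C_1R_0^2$. By Lemma \ref{lem:reduction}, for each $\ld\in(0,\theta')$ there is a constant $C$ such that $G_\ld(o,0)\le C$ for all $1$-solutions.

Now let $f$ be as in Theorem \ref{thm:main}, let $(x_1,t_1)\in P_{R/2,T/2}$, and put
\[
r=\min\big\{R/2,\ \sqrt{T/2},\ \ka^{-1/2},\ K^{-1/2}\big\},
\]
with the convention $0^{-1/2}=+\infty$. The rescaling at $(x_1,t_1)$ by $r$ restricts to a $1$-solution. Hence $G_\ld(x_1,t_1)\le Cr^{-2}$, which gives \eqref{e:LY}. This proves $(*)$.

If Theorem \ref{thm:main} holds for some $\ld$, then $G_\ld(o,-1)\le CR_i^{-2}$ along every blow-up sequence. Since $f(o,-1)\le C_2$, it follows that $\ld\in I$. If $\theta_*<1$, then $(*)$ with $\theta=\theta_*$ would therefore produce elements of $I$ larger than $\theta_*$. So $I=[0,1]$. Given any $\ld\in(0,1)$, we conclude by applying $(*)$ with $\theta=\ld$.
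\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rate}]
Let $\Lambda=\frac1T+\frac1{R^2}+\ka+K$ and fix $\ld\in(\frac1{1+\ep},1)$. By \eqref{e:LY} and \eqref{e:A},
\[
Z_t=Z\Big(sh_t+\frac{a_t}{a}\Big)\ge s\ld Z^2-C\Lambda Z\quad\text{on }P_{R/2,T/2}.
\]
So there is $C'=C'(n,p,\ep)$ such that $Z_t\ge\frac{s}{1+\ep}Z^2$ wherever $Z\ge C'\Lambda$. If $Z(x,t)\ge C'\Lambda$, then $Z(x,\cdot)\ge C'\Lambda$ on all of $[t,t_0]$. Integration then gives $1/Z(x,t)\ge\frac{s}{1+\ep}(t_0-t)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:liouville}]
In \eqref{e:LY}, let $R,T\to\infty$ and then $\ld\to1$. We obtain $f_t\ge f^p$, that is,
\begin{equation}\label{e:ode}
\p_t(f^{-s})\le-s .
\end{equation}
Hence $T_0<\infty$ and $f^{-s}\ge s(T_0-t)$. It remains to show that $f(\cdot,t_1)$ is constant for each $t_1<T_0$; the formula then follows by solving $f'=f^p$.

Since $f(\cdot,t_1)$ is bounded, we can translate time so that $t_1<0$ and
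\[
\sup_Mf(\cdot,t_1)=U(t_1),\qquad\text{where }U(t)=(s|t|)^{-1/s}.
\]
From now on $t\le t_1$. By \eqref{e:ode}, $f^{-s}-s|t|$ is nonincreasing in $t$, and it is nonnegative at $t_1$. So $\omega=1-f/U$ takes values in $[0,1)$, and
\begin{equation}\label{e:inf}
\inf_M\omega(\cdot,t_1)=0 .
\end{equation}
Suppose that $f(\cdot,t_1)$ is not constant. Then $b=f(o,t_1)^{-s}-s|t_1|>0$ at some point $o$. Consequently, for some $c>0$,
\begin{equation}\label{e:omega-o}
\omega(o,t)\ge1-\Big(1+\frac{b}{s|t|}\Big)^{-1/s}\ge\frac{c}{|t|}\qquad\text{for all }t\le t_1 .
\end{equation}

The function $\omega$ solves
\[
\omega_t-\De\omega=\frac{\Gamma(\omega)}{|t|},\qquad\Gamma(\omega)=\frac{(1-\omega)-(1-\omega)^p}{s}.
\]
On $[0,1]$ we have $0\le\Gamma(\omega)\le\omega$ and $\Gamma(\omega)\ge\omega-C_3\omega^2$ for some $C_3=C_3(p)$. In particular $\omega$ solves a linear equation with potential between $0$ and $1/|t|$. Let $R^2>|t_1|$ and $\chi=|t|\omega$. By \eqref{e:omega-o} and the Harnack inequality on $Q_{2R}(o,-R^2)$, there is $\mu\in(0,1)$, independent of $R$, such that $\chi(\cdot,-R^2)\ge\mu$ on $B_R$. Furthermore,
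\[
\chi_t-\De\chi=\Gamma(\omega)-\omega\ge-C_3\chi^2/t^2 .
\]

Let $\xi=1-d^2/R^2$ and $C_4=2(n+1)^2$. By (F1), $R^2\De\xi^2\ge8-8(n+1)\xi\ge-C_4\xi^2$ on $B_R$. Therefore
\[
\underline\chi=\mu\,\xi^2\exp\Big(-C_4\frac{t+R^2}{R^2}-\frac{C_3}{|t|}\Big)
\]
satisfies $\underline\chi\le1$ and $\underline\chi_t-\De\underline\chi\le-C_3\underline\chi/t^2$ on $B_R\times[-R^2,t_1]$. Also $\underline\chi\le\chi$ on the parabolic boundary. Wherever $\underline\chi>\chi$ we have $\chi^2\le\underline\chi$, and hence $(\p_t-\De)(\underline\chi-\chi)\le0$. The maximum principle gives $\chi\ge\underline\chi$. Letting $R\to\infty$, we find
\[
\chi(\cdot,t_1)\ge\mu e^{-C_4-C_3/|t_1|}>0\quad\text{on }M .
\]
This contradicts \eqref{e:inf}.
\end{proof}

\end{document}
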